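\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\sA}{\mathcal A}
\newcommand{\sB}{\mathcal B}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sU}{\mathcal U}
\newcommand{\sV}{\mathcal V}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Periods of elliptic Calabi--Yau threefolds]
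{Generic Torelli for elliptic Calabi--Yau threefolds over del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\to B$ be a smooth Calabi--Yau threefold in Weierstrass form over a del Pezzo surface of degree $d$. There are ten families of these, with $(h^{1,1},h^{2,1})=(11-d,11+29d)$. The largest consists of the resolved hypersurfaces of degree $18$ in $\PP(1,1,1,6,9)$.
\begin{enumerate}
\item No quadratic form of rank $1$ or $2$ solves the symbol equations of the Picard--Fuchs system. Hence two independent periods never vanish along the same divisor of smooth threefolds.
\item Along a boundary divisor where the volume stays bounded and $B$ becomes singular, the monodromy is finite and two independent periods do vanish.
\item We deduce the generic Torelli theorem for all ten families: a very general $X$ is determined by the rational Hodge structure $H^3(X,\Q)$.
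\end{enumerate}
\end{abstract}
\maketitle

\section{Introduction}

The period map of a moduli space of Calabi--Yau threefolds is always an immersion. The \emph{generic Torelli problem} asks whether it has degree one onto its image. The usual approach is to reconstruct a variety from the derivative of the period map by means of the symmetrizer lemma \cite{Do,DT}. For a Calabi--Yau threefold that derivative is a single cubic form, the Yukawa coupling, and the symmetrizer lemma yields nothing; see \cite[\S1]{V2}.

Voisin solved the problem for quintic threefolds \cite{V1}, and later for Calabi--Yau hypersurfaces in projective spaces of large dimension \cite{V2}. Other solved cases have few moduli or are governed by a symmetric domain. They include the mirror quintic \cite{U}, three families with two parameters \cite{CD}, and certain cyclic covers of $\PP^3$ \cite{SX}. On the other hand, stronger forms of the Torelli statement are false \cite{Sz,OR}.

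In this paper we solve the problem for the basic elliptic Calabi--Yau threefolds. Everything is over $\C$.

\begin{definition}
Let $B$ be a smooth del Pezzo surface, and put $L=-K_B$ and $d=L^2$. A \emph{triple} $(B,f,g)$ consists of $B$ and sections $f\in H^0(4L)$, $g\in H^0(6L)$. Its \emph{Weierstrass threefold} is the elliptic fibration $X\to B$ with affine equation
$$y^2=x^3+fx+g.$$
\end{definition}

A smooth such $X$ is Calabi--Yau. It is well known (see \cite{MV}) that $h^{1,1}(X)=11-d$, that $h^{2,1}(X)$ equals
$$h:=29d+11,$$
and that the triples give all small deformations of $X$. There is one family for each $d=1,\dots,9$, and a second one for $d=8$.

\begin{theorem}[Generic Torelli]\label{main}
Suppose that $X$ is a very general member of one of these ten families and that $X'$ is any smooth member of any of them. Then every isomorphism $H^3(X,\Q)\to H^3(X',\Q)$ of Hodge structures is a rational multiple of one induced by an isomorphism of the elliptic fibrations. In particular, the period map of each family has degree one onto its image.
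\end{theorem}

As far as we know this was open for each of the ten families. The analogue for elliptic surfaces with a section was proved by Chakiris \cite{Ch} over $\PP^1$, and by Shepherd-Barron \cite{SB} over curves of any genus when $p_g$ is large enough. As in \cite{SB}, we combine a study of the tensors of low rank attached to the period map with control of degenerations by the Minimal Model Program. For surfaces the tensors of rank one are abundant, and they locate the ramification of the classifying map. For threefolds it is the absence of such tensors that we use.

The argument has four steps. Fix $B$, and let $V$ be the vector space of pairs $(f,g)$.
\begin{enumerate}
\item Two independent periods cannot vanish along a hypersurface of $V$ that parametrizes smooth threefolds (Section \ref{rank}).
\item A family of bounded volume has a Weierstrass limit over a del Pezzo surface with quotient singularities (Section \ref{limits}). At a general point of a divisor of limits with singular base, the monodromy is finite and two independent periods vanish (Section \ref{boundary}).
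\item So a correspondence that preserves Hodge structures cannot match such a divisor with any divisor of $V$. It is therefore single-valued on $V$, and regular outside codimension $2$ (Section \ref{extend}).
\item The resulting map is linear and preserves the discriminant, from which we recover $B$, $f$ and $g$ (Section \ref{recover}).
\end{enumerate}
The study of a period map along boundary divisors goes back to \cite{Fr,Ch}, and the use of projective duality in the last step goes back to Andreotti \cite{An}.

\begin{remark}
We do not claim that the Yukawa coupling alone determines $X$. Weierstrass threefolds of Euler number zero, such as Schoen's fibre products, are not treated here.
\end{remark}

\section{Preliminaries on Weierstrass threefolds and their periods}\label{prelim}

Put $V_k=H^0(B,kL)$, so that $\dim V_k=1+k(k+1)d/2$, and $V=V_4\oplus V_6$. We also think of $(a_1,a_0)\in V$ as the polynomial $a_1x+a_0$. Each $v=(f,g)\in V$ gives a threefold $X_v$ with a canonical $3$-form $\Omega_v$, which is $dx/y$ times the tautological $2$-form of $B$ with values in $L$. The \emph{scaling} action of $\GG_m$ is
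$$c\cdot(f,g)=(c^2f,c^3g).$$
A choice of $\sqrt c$ identifies $X_{cv}$ with $X_v$, and then $\Omega_{cv}=c^{-1/2}\Omega_v$. Isomorphisms of triples do not include scaling. The stack of del Pezzo surfaces is smooth of dimension $10-2d$, so the stack of triples is smooth of dimension $h+1$.

Regard $V_k$ as the space of functions of weight $k$ on the punctured cone $B^\times=K_B-\{\text{zero section}\}$. Let $\sA$ be the Atiyah bundle, an extension of $T_B$ by $\sO_B$. Sections of $\sA(kL)$ are vector fields of weight $k$ on $B^\times$. We write $df$ and $dg$ for differentials on $B^\times$. By Euler's relation, $X_v$ is singular over $b\in B$ exactly when there is an $x_0$ with
\begin{equation}\label{sing}
3x_0^2+f=0\quad\text{and}\quad x_0\,df+dg=0\quad\text{at }b.
\end{equation}
This holds, with $x_0=0$, if $df=dg=0$ at $b$.

\begin{lemma}\label{pos}
\begin{enumerate}
\item $kL$ is very ample for $k\ge3$. The embedding by $3L$ is projectively normal, and its ideal is generated in degrees at most $3$.
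\item $V_aV_b=V_{a+b}$ for $a,b\in\{4,6\}$. If $\zeta\subset B$ has length at most $2$, then $H^0(I_\zeta(6L))\,V_4=H^0(I_\zeta(10L))$.
\item $\sA(3L)$ and $\sA(4L)$ are generated by their sections.
\end{enumerate}
\end{lemma}

\begin{proof}
The standard presentations of the anticanonical rings give very ampleness and projective normality. Kodaira vanishing then shows that the ideal sheaf is $3$-regular.

The sheaves $\sO(4L)$, $\sO(6L)$ and $I_\zeta(6L)$ are $0$-regular with respect to the free ample bundle $2L$. This gives (2).

For (3) it is enough to generate $T_B((j+2)L)=\Omega^1_B((j+3)L)$ for $j=1,2$. The forms $js\,dt-3t\,ds$, with $s\in V_j$ and $t\in V_3$, do so at any point where some $s$ is non-zero, because $3L$ is very ample. The only remaining case is $j=d=1$, at the base point of $|L|$. There the forms $t\,ds$ suffice.
\end{proof}

Let $T$ be the total space of $2L$. A point $p=(b,x)$ of $T$ defines, up to a scalar, the functional $\ev_p=(x\ev_b,\ev_b)$ on $V$.

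\begin{lemma}\label{disc}
The locus $D\subset V$ of singular threefolds is an irreducible hypersurface. At a general point of $D$ the threefold has exactly one singularity, an ordinary node, at some $p\in T$, and the conormal line to $D$ is $\C\ev_p$. These nodes are dense in $T$.
\end{lemma}

\begin{proof}
The system $\C x^3\oplus V$ embeds $T$, and $V$ already generates $1$-jets. So $D$ is an affine open part of the dual variety. The embedded $T$ contains no open piece of a line, since $(B,6L)$ contains no lines and the fibres of $T\to B$ are cubic curves. The lemma now follows from the biduality theorem.
\end{proof}

\begin{lemma}\label{aut}
Among triples whose threefold is smooth or has one node, those with a non-trivial automorphism have codimension at least $2$.
\end{lemma}

\begin{proof}
The automorphism group is finite, because it is linear and $X$ is not uniruled. Suppose that $\sigma\ne1$ fixes a subspace of codimension at most $1$ in the tangent space to the stack. That tangent space contains $V/H^0(T_B)$, so
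$$\dim V-\dim V^\sigma\le 1+h^0(T_B)=1+\max(0,2d-10).$$
Choose an eigenbasis $(t_i)$ of $V_3$, and two eigenvectors $s_1,s_2\in V_3$ with different eigenvalues. For one value of $j$, at least half of the products $s_jt_i$ are not invariant. So $\dim V-\dim V^\sigma>3d$, a contradiction.
\end{proof}

Let $\sM$ denote the fine moduli space of triples of degree $d$ that have no automorphisms and whose threefold is smooth or has one node. It is a smooth algebraic space, and it is separated by the Matsusaka--Mumford theorem. For $\alpha\in H_3(X_v,\C)$ write $P_\alpha=\int_\alpha\Omega$ for the corresponding \emph{period}.

\begin{proposition}\label{local}
\begin{enumerate}
\item If $X_v$ is smooth, then the periods embed the Kuranishi space of the triple in $H^3(X_v,\C)$.
\item Suppose that $X_v$ has one node, with vanishing cycle $\delta$. Then $P_\delta$ is a local equation of the discriminant. The periods $P_\alpha$ for $\alpha\in\delta^\perp$ are holomorphic at $v$, and they embed the Kuranishi space in $(\delta^\perp)^\vee$.
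\item If $B$ is fixed and $\alpha\neq0$, then $P_\alpha$ is not identically zero on $V$. Equivalently, the classes of the forms $\Omega_v$, for $v$ in any small open set, span $H^3$.
\end{enumerate}
\end{proposition}

\begin{proof}
The zero section is rigid and $H^1(\sO_X)=0$. So a first order deformation of the triple that is trivial on $X$ is a scaling. Now (1) is the local Torelli theorem.

In (2), the statement about $P_\delta$ is the usual computation at a node. Classes in $\delta^\perp$ are represented by cycles that avoid the node, so their periods are holomorphic. Along the discriminant they are the periods of a small resolution $\widehat X_v$. This is a Moishezon manifold with trivial canonical bundle, so it has a Hodge decomposition and the proof of (1) applies to it. The transverse direction is detected by $P_\delta$.

The classes whose period is identically zero form a subspace that is preserved by monodromy. By (2) it contains no vanishing cycle. So, by the Picard--Lefschetz formula, it is orthogonal to all of them, and hence is fixed pointwise by $\pi_1(V-D)$. But scaling by the unit circle gives a loop whose monodromy is $y\mapsto-y$. This acts as $-1$ on $H_3$, since the quotient is a $\PP^1$-bundle over $B$. That proves (3).
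\end{proof}

\section{Tensors of low rank and the vanishing of periods}\label{rank}

Fix $B$ and $v=(f,g)\in V-D$. By Lemma \ref{pos}, multiplication gives a surjection
$$m:\Sym^2V\to R:=V_{12}\oplus xV_{10}\oplus x^2V_8.$$
Let $J_v\subset R$ be spanned by the elements
\begin{equation}\label{J}
c(3x^2+f),\qquad x\,\xi f+\xi g,\qquad x^2\,\eta f+x\,\eta g,
\end{equation}
where $c\in V_8$, $\xi\in H^0(\sA(6L))$ and $\eta\in H^0(\sA(4L))$. Let $\Sigma_v$ be the space of symmetric forms $q(a,b)=\lambda(ab)$ on $V$, where $\lambda\in R^\vee$ kills $J_v$.

\begin{lemma}\label{symbol}
Suppose that a period $P$ vanishes to order exactly $k\ge2$ at $v$, with leading form $Q$. Then every derivative of $Q$ of order $k-2$ lies in $\Sigma_v$.
\end{lemma}

\begin{proof}
We use Griffiths' reduction of poles \cite{G1}. Put $F=y^2-x^3-fx-g$. The space $B^\times\times\C^2_{x,y}$ has a natural volume form of weight $6$. Let $\theta$ be its contraction with the Euler field.

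Every $3$-cycle can be moved off the zero section, as $H_1(B)=0$. So $P=\int\theta/F$, integrated over a tube in the total space of $2L\oplus3L$. Then $\partial_aP=\int a\theta/F^2$ for $a\in V$, and $\partial_sP=2\int m(s)\theta/F^3$ for $s\in\Sym^2V$. If $\chi$ is a vector field of weight $6$, then Stokes' theorem gives
$$2\int\frac{(\chi F)\,\theta}{F^3}=\int\frac{(\dv\chi)\,\theta}{F^2}.$$
Take $\chi$ to be $c\,\partial_x$, $\xi$ or $x\eta$. Then $-\chi F$ is the corresponding element of (\ref{J}), and $\dv\chi\in V$.

So for each $s\in m^{-1}(J_v)$ the periods satisfy a holomorphic differential equation near $v$, of the second order, whose principal symbol at $v$ is $s$. Taking terms of lowest degree gives $\partial_sQ=0$. The same equation then holds for all derivatives of $Q$.
\end{proof}

\begin{theorem}\label{lowrank}
If $X_v$ is smooth, then $\Sigma_v$ contains no form of rank $1$ or $2$.
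\end{theorem}

\begin{proof}
Suppose that $q$ is such a form. Write its functional as $(\lambda_0,\lambda_1,\lambda_2)$ on $V_{12}\oplus V_{10}\oplus V_8$. Then
\begin{align}
3\lambda_2(c)+\lambda_0(fc)&=0,\label{r1}\\
\lambda_1(\xi f)+\lambda_0(\xi g)&=0,\label{r2}\\
\lambda_2(\eta f)+\lambda_1(\eta g)&=0.\label{r3}
\end{align}
Let $\rho\le2$ be the rank of $q$ on $V_6$. In each case we shall find a singular point of $X_v$.

Suppose first that $\rho\ge1$. The functional $\lambda_0$ defines a Gorenstein quotient $A$ of $\Sym V_3$ with socle in degree $4$, and $\dim A_2=\rho$. Macaulay's bound gives $\dim A_1=\dim A_3\le\rho$, so the Hilbert function of $A$ is $(1,\rho,\rho,\rho,1)$. Hence, in degrees at most $3$, $A$ is the co-ordinate ring of a subscheme $\zeta\subset\PP(V_3^\vee)$ of length $\rho$. By Lemma \ref{pos}(1), $\zeta\subset B$. The functional $\lambda_0$ factors through $H^0(\zeta,12L)$, and it generates the dual of this space as an $\sO_\zeta$-module.

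The kernel of $q|_{V_6}$ is $H^0(I_\zeta(6L))$. It is also orthogonal to $xV_4$, for otherwise $q$ would have rank at least $\rho+2$. By Lemma \ref{pos}(2), $\lambda_1$ then factors through $H^0(\zeta,10L)$. So $\lambda_1(\cdot)=\lambda_0(x_0\,\cdot)$ for some $x_0\in H^0(\zeta,2L)$. By Lemma \ref{pos}(1) and (3), the sections of $\sA(6L)$ restrict onto its sections over $\zeta$. Therefore (\ref{r2}) gives
$$x_0\,df+dg=0\quad\text{on }\zeta.$$

If $\rho=2$, then $q$ and $q|_{V_6}$ have equal rank. Given $a\in V_4$, choose $\tilde a\in V_6$ that restricts to $x_0a$ on $\zeta$. Then $xa-\tilde a$ is orthogonal to $V_6$, so it lies in the kernel of $q$. It follows that $\lambda_2(c)=\lambda_0(x_0^2c)$ for all $c\in V_8$. Now (\ref{r1}) gives $3x_0^2+f=0$ on $\zeta$, and (\ref{sing}) holds.

If $\rho=1$, then $\zeta$ is a point. Equations (\ref{r1}) and (\ref{r3}) give $3x_0\,dg=f\,df$ there, so $(3x_0^2+f)\,df=0$. Either $3x_0^2+f=0$ or $df=dg=0$, and in both cases $X_v$ is singular.

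Finally suppose that $\rho=0$. Then $\lambda_0=0$ and $\lambda_2=0$, and $\lambda_1$ pairs $V_6$ and $V_4$ with rank $1$. We claim that $\lambda_1$ is evaluation at a point $b$ of $B$.

Suppose that $\lambda_1(sV_9)\ne0$ for some $s\in V_1$. Then $\lambda_1(s\,\cdot)$ pairs $V_6$ and $V_3$ with rank $1$, so it is evaluation of cubics at a point $b\in\PP(V_3^\vee)$. By Lemma \ref{pos}(1), $b\in B$. So $H^0(I_b(6L))$ is orthogonal to $xV_4$, and the claim follows from Lemma \ref{pos}(2). Otherwise $\lambda_1$ kills $V_1V_9$. This space is $V_{10}$ if $d\ge2$, which is impossible. If $d=1$, it is $H^0(I_b(10L))$, where $b$ is the base point of $|L|$. This proves the claim.

Now (\ref{r2}) and (\ref{r3}) give $df=dg=0$ at $b$.
\end{proof}

\begin{corollary}\label{two}
Let $Z$ be a germ of a hypersurface in $V-D$. The classes $\alpha$ such that $P_\alpha$ vanishes on $Z$ form a space of dimension at most $1$.
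\end{corollary}

\begin{proof}
Suppose not, and let $v$ be a smooth point of $Z$. Then there is $\alpha\ne0$ such that $P_\alpha$ vanishes on $Z$ and $dP_\alpha(v)=0$. By Proposition \ref{local}(3), $P_\alpha$ has a leading form $Q\neq0$, of degree $k\ge2$. It is divisible by the linear form $\mu$ that defines $T_vZ$.

Write $Q=\mu^jQ'$ with $Q'$ prime to $\mu$. By differentiating along $T_vZ$ we can reduce $Q$ to $\mu^j$ if $j\ge2$, and to $\mu$ times a non-zero linear form if $j=1$. So in either case $Q$ has a derivative of order $k-2$ whose rank is $1$ or $2$. This contradicts Lemma \ref{symbol} and Theorem \ref{lowrank}.
\end{proof}

\section{Limits of bounded volume}\label{limits}

We now allow the base to be a del Pezzo surface with \emph{T-singularities}, that is, quotient singularities that have a $\Q$-Gorenstein smoothing. The sections $f$ and $g$ are then sections of the reflexive sheaves $4L$ and $6L$, and $X$ means the Weierstrass threefold over the smooth locus of the base.

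The \emph{volume} of a triple is $\vol=\int_X|\Omega|^2$. Integration along the fibres gives
\begin{equation}\label{volume}
\vol=\int_B\psi(j)\,(|f|^3+|g|^2)^{-1/6},
\end{equation}
where $j$ is the $j$-invariant and $\psi$ is bounded above and below by positive multiples of $1+\log^+|j|$.

\begin{definition}
A triple is \emph{admissible} if $4f^3+27g^2\ne0$ and its volume is finite.
\end{definition}

Finite volume means that $\Omega$ is holomorphic on a smooth projective model $Y$ of $X$. So admissibility is a constructible condition, and it implies that $Y$ is not uniruled. In particular, an admissible triple has a finite stabilizer in the linear group $\Aut B\times\GG_m$.

The next result is a Weierstrass form of the familiar link between bounded volume and canonical limits; compare \cite{W}.

\begin{proposition}\label{limit}
Let $C$ be a smooth curve and $0\in C$. Suppose that $(B_t,f_t,g_t)$ is an algebraic family of triples over $C-\{0\}$, with smooth threefolds, such that $f_t$ and $g_t$ are non-zero and have no common component. Assume that the volume stays between two positive constants as $t\to0$.

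Then, after a finite base change, the family extends to a $\Q$-Gorenstein family whose fibre over $0$ is an admissible triple.
\end{proposition}

\begin{proof}
Shrink $C$ as necessary. By semistable reduction there is a smooth projective model $\sB_1\to C$, with reduced central fibre, that dominates the given family and has the following two properties.
\begin{enumerate}
\item Regard $f^3$ and $g^2$ as rational sections of $-12K_{\sB_1/C}$. A general member of the pencil that they span has divisor $12F+G$, where $G$ moves without base points and $F=\sum c_iF_i$ is a $\Q$-divisor.
\item The union of $F$, $G$, the central fibre and $j^{-1}(\infty)$ has simple normal crossings.
\end{enumerate}
We include all components of the central fibre among the $F_i$.

Since $X_t$ is smooth, $dg_t\ne0$ wherever $f_t=g_t=0$. So the image of $G$ in $B_t$ has multiplicity at most $2$ everywhere, and with coefficient $1/12$ it defines a terminal pair. Hence $c_i<0$ for every horizontal divisor that is exceptional over $B_t$.

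Locally the integrand of (\ref{volume}) is comparable to $\psi(j)\prod|z_i|^{-2c_i}$ times the square norm of a generator of $K_{\sB_1/C}$, where $z_i$ is an equation of $F_i$. So the volume tends to infinity in each of the following cases: some vertical $c_i$ is positive; two vertical components with $c_i=0$ meet; $j\equiv\infty$ on a vertical component with $c_i=0$. It tends to zero if all vertical $c_i$ are negative. By hypothesis, none of these four things happens.

Thus $K_{\sB_1}+G/12$ is $\Q$-linearly equivalent over $C$ to the effective divisor $-F$. Run the MMP for this pair over $C$ (see \cite{KM}). It can only contract components of $F$ with $c_i<0$, and at the end the image of $-F$ is nef. That image has no horizontal part, by the negativity lemma on the generic fibre. It has no vertical part either, by Zariski's lemma, because it misses some component of the central fibre.

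So we obtain a model $\sB$, with generic fibre unchanged and central fibre $B_0$, such that $(\sB,G/12+B_0)$ is crepant birational to the sub-pair $(\sB_1,F+G/12+\sB_{1,0})$. In this sub-pair the components of coefficient $1$ are disjoint and all other coefficients are less than $1$. Hence $(\sB,G/12+B_0)$ is plt, and the connected divisor $B_0$ is irreducible and normal.

Now replace $\sB$ by the log canonical model of $(\sB,(\frac1{12}+\epsilon)G)$ over $C$. This is crepant for the plt pair, and it makes $-K_\sB\sim_\Q G/12$ ample. By adjunction $B_0$ has quotient singularities, and the family is $\Q$-Gorenstein \cite[\S2]{HP}.

Since $c_i=0$ along $B_0$, both $f$ and $g$ are regular there and they do not both vanish. Also $j\not\equiv\infty$ on $B_0$, so the limit discriminant is non-zero. The limit has finite volume by Fatou's lemma.
\end{proof}

\section{The boundary divisors with singular base}\label{boundary}

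Let $\sN$ be the stack of triples over del Pezzo surfaces of degree $d$ with T-singularities, in $\Q$-Gorenstein families. We use the following facts from \cite[\S\S2, 3]{HP}. These surfaces have unobstructed $\Q$-Gorenstein deformations and no local-to-global obstructions, and $h^0(kL)$ is the same for them as for a smooth surface. Hence $\sN$ is smooth of dimension $h+1$.

It also follows that, outside codimension $2$, a singular base $B_0$ has just one singular point $o$, whose $\Q$-Gorenstein deformation space has dimension one. The versal deformation of $o$ is
\begin{equation}\label{wahl}
(uv-z^n=t)\subset\C^3/\mu_r,\qquad\text{with weights }(1,-1,a),\quad\gcd(a,r)=1.
\end{equation}
Here either $(n,r)=(2,1)$ and $o$ is of type $A_1$, or $n=r\ge2$ and $o$ is the Wahl singularity $\frac1{r^2}(1,ra-1)$. The bundle $rL$ is Cartier. Locally $f$ and $g$ are functions on $\C^3$ of weights $4a$ and $6a$. On the smooth chart of $o$ we use co-ordinates $\xi,\eta$ with $u=\xi^n$, $v=\eta^n$ and $z=\xi\eta$.

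\begin{lemma}\label{index}
If $B_0$ carries an admissible triple, then $r\le6$.
\end{lemma}

\begin{proof}
Choose $b$ with $0<b<r$ and $ab\equiv1\pmod r$. The monomial $\xi^i\eta^j$ defines a local section of $kL$ exactly when $(p,q)=(i-k,j-k)$ satisfies $p+(ra-1)q\equiv0\pmod{r^2}$. This means that
$$(p,q)=m(r-b,-b)+l(r,r)\quad\text{with }m,l\in\mathbb Z,$$
and then $bp+(r-b)q=lr^2$. If $l<0$, then $q\le-r$ when $m\ge0$, and $p\le-r$ when $m\le0$.

So if $r\ge7$ and $k\le6$, then $l\ge0$. Give $\xi$ and $\eta$ the weights $b$ and $r-b$. Then $f$ has order at least $4r$, $g$ has order at least $6r$, and $d\xi\wedge d\eta$ has weight $r$. Therefore (\ref{volume}) diverges at $o$.
\end{proof}

\begin{lemma}\label{reider}
Suppose that $r\le6$ and that $(f,g)$ is general on $B_0$. Then $X$ is smooth over $B_0-\{o\}$. If $r\ne5$, then $4f^3+27g^2$ does not vanish at $o$. If $r=5$, then the coefficient of $z$ in $g$ is non-zero.
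\end{lemma}

\begin{proof}
We use Reider's method \cite{R} on the smooth stack with coarse space $B_0$. Let $\zeta$ be a finite closed substack, and put $M=(k+1)L$. We claim that $H^1(I_\zeta(kL))=0$ if $k=6$ and $\deg\zeta\le1$, or if $k=4$ and $\deg\zeta\le1/16$.

If not, Serre duality gives a non-split extension
$$0\to\sO\to\mathcal E\to I_\zeta(M)\to0,$$
and $c_1(\mathcal E)^2>4c_2(\mathcal E)$. Bogomolov's inequality holds for slope semistable torsion-free sheaves on smooth projective orbifold surfaces \cite{Ka,JKS}. So $\mathcal E$ has a saturated subsheaf of rank one and class $M-\Gamma$, such that
$$L\cdot\Gamma<\tfrac12L\cdot M\quad\text{and}\quad\Gamma\cdot(M-\Gamma)\le\deg\zeta.$$
This subsheaf maps injectively to $I_\zeta(M)$, so we can take $\Gamma$ to be effective. Moreover $\Gamma\ne0$. Otherwise the extension would split over a subsheaf of finite colength, and so would split, since $\Ext^1(\mathcal F,\sO)=0$ for $\mathcal F$ of finite length.

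Put $e=L\cdot\Gamma$. Then $1/6\le1/r\le e<(k+1)d/2$. By the Hodge index theorem,
$$\deg\zeta\ge(k+1)e-\frac{e^2}d\ge\frac{k+1}6-\frac1{36}.$$
This contradiction proves the claim.

Taking $\zeta$ to be a smooth point shows that $|6L|$ is free on $B_0-\{o\}$, and Bertini's theorem gives the first statement. Taking $\zeta$ to be the reduced point $o$ shows that $g(o)\ne0$ if $r$ divides $6$, and that $f(o)\ne0$ if $r=4$. When $r=5$, take $\zeta$ to be defined by $(\xi,\eta)^3$, which has degree $6/25$.
\end{proof}

\begin{proposition}\label{exotic}
Let $E\subset\sN$ be a divisor over which the base is singular, and whose general triple is admissible. At a general point of $E$ the local monodromy on $H^3$ is finite. Moreover, two linearly independent rational homology classes annihilate the $(3,0)$-part of the limit Hodge structure.
\end{proposition}

\begin{proof}
Near a general point of $E$, all threefolds off $E$ are smooth. Take a disc transverse to $E$, so that the total space of the family of bases is $\C^3/\mu_r$ near $o$. Let $U$ be the Weierstrass family over a Milnor ball in $\C^3$, and let $U_t$ be its fibre over $t\ne0$. Then $U_t/\mu_r\subset X_t$, and by Lemma \ref{reider} the rest of the family is smooth. We shall prove the following two statements.
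\begin{enumerate}
\item[(a)] On $H_3(U_t,\Q)$ the intersection form is non-degenerate and the monodromy has finite order. The $\mu_r$-invariant part $I$ has dimension $2$.
\item[(b)] The periods of the classes in $I$ tend to $0$ with $t$.
\end{enumerate}

Granting these, $I$ injects into $H_3(X_t,\Q)$, and $H_3(X_t,\Q)=I\oplus I^\perp$. The variation of the monodromy has its image in $I$, so the monodromy is trivial on $I^\perp$. It is therefore finite. The period map then extends across $E$ on a finite cover \cite{G2}, so the limit Hodge structure is the same along every arc through the given point. The volume is bounded below, by Fatou's lemma, and so (b) shows that $I$ annihilates the limit of $H^{3,0}$.

It remains to prove (a) and (b). Let $M_t$ be the Milnor fibre $uv-z^n=t$, and let $\Gamma_0$ be the fibre of $U$ over the origin.

Suppose that $r\neq5$. Then $\Gamma_0$ is smooth, and $H_3(U_t)=H_2(M_t)\otimes H_1(\Gamma_0)$. The first factor is the lattice $A_{n-1}$, with monodromy of finite order. If $r\ge2$, then $\mu_r$ acts on the first factor by the sum of all its non-trivial characters, and on the second by two non-trivial characters. So $\dim I=2$, and this also holds if $r=1$. The periods are $O(|t|^{1/n})$.

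Suppose that $r=5$. Then $f(0,0,z)=O(z^4)$ and $g(0,0,z)=cz+O(z^6)$ with $c\ne0$. So $\Gamma_0$ is a cuspidal cubic and $U$ is smooth. At the cusp, $(u,v,x,y)$ are co-ordinates on $U$ and $z$ is a function of them.

Consider the surface where $\partial t/\partial u=\partial t/\partial v=0$. On it $u$ and $v$ are divisible by $z^4$, so $y^2-x^3$ is a unit times $z$, and $t$ is a unit times $z^5$. By the equivariant splitting lemma, followed by a rescaling of $x$ and $y$, there are co-ordinates at the cusp in which
$$t=uv-(y^2-x^3)^5.$$
This is weighted homogeneous, and the weights of the four variables add up to $7/6$. So its Milnor fibre $\Phi$ has monodromy of finite order, and the periods on $\Phi$ are $O(|t|^{1/6})$.

The manifold $\Phi$ is the double suspension of the curve $(y^2-x^3)^5=1$. So $H_3(\Phi)$, with its intersection form up to sign, is $H_1$ of that curve. The curve consists of five once-punctured tori, which $\mu_5$ permutes cyclically. Hence the form is non-degenerate and the invariants have dimension $2$.

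Finally we show that $H_3(\Phi)\to H_3(U_t)$ is an isomorphism. It is injective because the form is non-degenerate. Let $\mathcal R^q$ be the sheaves of nearby cycles on $\Gamma_0$, which is homeomorphic to $S^2$. Then $\mathcal R^1=0$, and $\mathcal R^3$ is supported at the cusp with stalk $H^3(\Phi)$. The constant sheaf $H^2(M_t)$ maps to $\mathcal R^2$, isomorphically away from the cusp, so $H^1(\Gamma_0,\mathcal R^2)=0$. By the Leray spectral sequence, $H^3(U_t)\to H^3(\Phi)$ is injective, as required.
\end{proof}

\section{Extending a Hodge correspondence}\label{extend}

Fix one of the ten families. Let $S$ be a smooth irreducible variety with a smooth surjection onto the stack of the relevant del Pezzo surfaces, and let $\sV\to S$ be the vector bundle with fibres $V$. Since $b_3=58d+24$, the threefolds in Theorem \ref{main} have the same value of $d$.

If $X_z$ is smooth or has one node, write $\widehat X_z$ for $X_z$ or for a small resolution, respectively.

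\begin{lemma}\label{count}
Let $Z\subset\sV$ be irreducible, of codimension $c\le1$. Suppose given countably many families of admissible triples, each with fewer than $h-c$ parameters up to isomorphism and scaling. Then, for $z$ outside a meagre subset of $Z$, no member of these families has a smooth model $Y$ with a $\Q$-linear map $H^3(Y)\to H^3(\widehat X_z)$ that takes $\Omega$ to a non-zero multiple of $\Omega_z$.
\end{lemma}

\begin{proof}
Stratify the families so that they have simultaneous resolutions, and cover them by countably many simply connected charts. Each chart and each rational linear map yields an analytic image, of dimension less than $h-c$, in $\PP(H^3(\widehat X_z,\C))$. By Proposition \ref{local}, the lines $\C\Omega_z$ form locally a family of dimension at least $h-c$. Now apply Baire's theorem.
\end{proof}

By the theorem of Cattani, Deligne and Kaplan \cite{CDK}, the isomorphisms $\phi:H^3(X_v,\Q)\to H^3(X',\Q)$ of Hodge structures form countably many algebraic families. Those that do not dominate $\sV$ miss the very general $v$. For the others, Lemmas \ref{aut} and \ref{count} show that the general $X'$ comes from a point $m'$ of $\sM$. Scale $m'$ so that
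\begin{equation}\label{norm}
\phi(\Omega_v)=\Omega_{m'}.
\end{equation}
By Proposition \ref{local}(1), $v$ and a flat $\phi$ determine $m'$ locally. So it is enough to consider one irreducible family $W$ of points $(v,m',\phi)$ satisfying (\ref{norm}) that is finite and \'etale over a dense Zariski open $\sU\subset\sV$.

Simultaneous scaling of $v$ and $m'$ preserves (\ref{norm}), and the choice of $\sqrt c$ does not affect $\phi$. So we can suppose that $\GG_m$ acts on $W$ and on $\sU$. The morphism $W\to\sM$ is smooth: near any point of $W$, the map $\phi$ identifies the two $(h+1)$-dimensional germs that are traced out by the periods.

A flat endomorphism of $H^3$ that preserves each line $\C\Omega_v$, for $v$ in an open set, is a scalar, by Proposition \ref{local}(3). Applying this to $\phi^*\phi$ shows that $\phi$ preserves the cup product up to a constant. Therefore $\vol(m')$ is a constant multiple of $\vol(v)$.

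Let $\overline W\to\sV$ be the normalization of $\sV$ in $W$.

\begin{proposition}\label{codim1}
Let $\widetilde Z\subset\overline W$ be a prime divisor whose image $Z\subset\sV$ dominates $S$. At a general point of $\widetilde Z$, the morphism $\overline W\to\sV$ is \'etale and the map $m':\overline W\dashrightarrow\sM$ is regular. Moreover, $m'$ is nodal there exactly when $Z$ is the discriminant.
\end{proposition}

\begin{proof}
It is enough to treat one point $w\in\widetilde Z$, whose image $z$ we choose outside a meagre subset of $Z$. Take a general algebraic arc $(v_t,m'_t,\phi)$ through $w$. Since $X_z$ is smooth or has one node, the volume of $v_t$ has a finite positive limit. Hence so does the volume of $m'_t$, and Proposition \ref{limit} gives an admissible limit $m'_0\in\sN$.

Let $Y$ be a smooth model of the threefold of $m'_0$. It is birational to a component of the central fibre of a semistable model of the threefolds $X'_t$. In Steenbrink's weight spectral sequence \cite{St}, the terms next to $H^3(Y)$ have no part of type $(3,0)$. So the smallest Hodge substructure of $H^3(Y)$ that contains $\Omega$ is a subquotient of $\mathrm{Gr}^W_3H^3_{\lim}(X'_t)$, and $\phi$ identifies this last group with $H^3(\widehat X_z)$. By semisimplicity there is a morphism $H^3(Y)\to H^3(\widehat X_z)$ that is non-zero on $\Omega$.

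Admissible triples have finite stabilizers. So those in a scaling-invariant substack of $\sN$ of codimension $2$ depend on at most $h-2$ parameters. By Lemma \ref{count}, $m'_0$ avoids any countable collection of such substacks that is fixed in advance. Hence either $m'_0\in\sM$, or $m'_0$ is a point to which Proposition \ref{exotic} applies.

The second alternative is impossible. If $X_z$ is nodal, then the monodromy along the arc has infinite order. If $X_z$ is smooth, then by Corollary \ref{two} and the choice of $z$, no two independent rational classes have periods that vanish at $z$. Both conclusions contradict Proposition \ref{exotic}.

So $m'_0\in\sM$. Comparing monodromies shows that $m'_0$ is nodal exactly when $z$ is, and that $\phi$ then matches the lines spanned by the two vanishing cycles.

Let $\Pi$ and $\Pi'$ be the maps of Proposition \ref{local}(1) or (2), defined near $z\in\sV$ and near $m'_0\in\sM$. Their images are manifolds $\sL$ and $\sL'$ of dimension $h+1$. The manifolds $\phi\sL$ and $\sL'$ have the same germ at $\Pi'(m'_t)$ for all small $t\ne0$. So their intersection has dimension $h+1$ at $\Pi'(m'_0)$, and they have the same germ there too.

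Thus $s=\Pi'^{-1}\circ\phi\circ\Pi$ is a holomorphic map from a ball $N$ around $z$ to $\sM$. It agrees with $m'$ on the sheet of $W$ through the arc, and so also on every continuation of that sheet over $N\cap\sU$. By (\ref{norm}) and Proposition \ref{local}(3), the germ of $m'$ determines $\phi$. So the sheet is single-valued over $N\cap\sU$. Hence $\overline W\to\sV$ is \'etale at $w$, and the rational map $m'$ is holomorphic, and therefore regular, at $w$.
\end{proof}

\begin{corollary}\label{section}
Suppose that $B$ is general. Over $V$, the cover $W$ is a disjoint union of sections. Each defines a $\GG_m$-equivariant morphism $s:V^\circ\to\sM$, where $V-V^\circ$ has codimension at least $2$. The general point of $D$ is mapped to a nodal triple.
\end{corollary}

\begin{proof}
The restriction of $\overline W$ to $V$ is normal, finite over $V$, and \'etale in codimension $1$. By purity of the branch locus it is \'etale, and $V$ is simply connected. The connected group $\GG_m$ preserves each sheet.
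\end{proof}

\section{Recovering the triple, and generic Torelli}\label{recover}

Fix a morphism $s$ as in Corollary \ref{section}, and write $s(f,g)=(B',f',g')$. For general $(f,g)$ the curve $g'=0$ on $B'$ is smooth and irreducible, because $W\to\sM$ is smooth.

\begin{proposition}\label{linear}
The surface $B'$ is constant. With respect to a suitable trivialization, $f'=A_4f$ and $g'=A_6g$, where $A_k:H^0(B,kL)\to H^0(B',kL')$ is linear.
\end{proposition}

\begin{proof}
Since $V^\circ$ is simply connected, we can blow down the surfaces $B'$ simultaneously and equivariantly. This gives a bundle $\mathcal P\to V^\circ$ that is either a $\PP^2$-bundle or a product of two $\PP^1$-bundles. We push $f'$ and $g'$ down to $\mathcal P$. At a general point $v_0=(f_0,g_0)$ of $V^\circ$, the curve $g'=0$ in the fibre is reduced and irreducible. Its only singularities are points of multiplicity $6$ at the centres of the blow-up.

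The bundle $\mathcal P$ is given by one or two Azumaya algebras. Their reflexive extensions to $V$ are locally free in codimension $2$. They are Azumaya wherever they are locally free, since a locally free algebra fails to be so only along a divisor. Hence $\mathcal P$, $f'$ and $g'$ extend equivariantly over the complement of a closed cone $Z_3\subset V$ of codimension at least $3$. We can assume that $Z_3$ contains $(f=0)$ and $(g=0)$.

We shall trivialize $\mathcal P$ by restricting it to rational curves through $v_0$, as in \cite[Ch.~I, \S3.2]{OSS}. For $v=(f,g)$ define an equivariant map
$$\gamma_v:\C^2-\{0\}\to V,\qquad(\sigma,\tau)\mapsto(\sigma^2f_0+\tau^2f,\ \sigma^3g_0+\tau^3g).$$
For $v$ outside a subset of codimension at least $2$, the image of $\gamma_v$ misses $Z_3$. Then $\gamma_v^*\mathcal P$ descends to $\PP^1$, where it has the form
$$\PP(\sO(a)\oplus\sO(b)\oplus\sO)\quad\text{or}\quad\PP(\sO(a)\oplus\sO)\times_{\PP^1}\PP(\sO(b)\oplus\sO),$$
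with $a\ge b\ge0$. On it $g'$ is a section of $-6K_{\mathrm{rel}}\otimes\sO(3)$. In the corresponding affine co-ordinates $\xi,\eta$ on the fibres, the coefficient of $\xi^i\eta^j$ in $g'$ is a section of
$$\sO\bigl(3+a(i-6)+b(j-6)\bigr).$$

If $a>b=0$, then every monomial that occurs has $i\ge3$, so the curve $g'=0$ is not reduced. If $b>0$, then every such monomial has $a(i+j)\ge6a+3$, so the curve has a point of multiplicity at least $7$. Neither can happen over $v_0=\gamma_v(1,0)$. So $a=b=0$.

The triviality of this bundle identifies the fibre of $\mathcal P$ over $v=\gamma_v(0,1)$ with the fibre over $v_0$, algebraically in $v$. The identification is $\GG_m$-invariant, because $\gamma_{cv}(\sigma,\tau)=\gamma_v(\sigma,c\tau)$. So $\mathcal P$ is equivariantly trivial outside codimension $2$. Then $f'$ and $g'$ are polynomial maps on $V$, of weights $2$ and $3$. Since $f$ has weight $2$ and $g$ has weight $3$, the map $f'$ is linear in $f$ and $g'$ is linear in $g$.

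The curves $g'=0$ therefore form a linear system whose general member is irreducible. By Bertini's theorem the singular points of that member do not move. They are the centres of the blow-up, so $B'$ is constant.
\end{proof}

\begin{proposition}\label{scalar}
There is an isomorphism $B\cong B'$ under which $A=A_4\oplus A_6$ is a scaling.
\end{proposition}

\begin{proof}
Suppose that $Av_1=0$. By (\ref{norm}), every period is then constant in the direction $v_1$. Apply this to $P_\delta$ at the general points of $D$. By Lemma \ref{disc} and Proposition \ref{local}(2), $\ev_p(v_1)=0$ for all $p$ in a dense subset of $T$, so $v_1=0$. Thus $A$ is injective, and hence bijective.

By Corollary \ref{section}, $A(D)=D'$. So the transpose $A^t$ carries the conormal lines $\C(x'\ev_{b'},\ev_{b'})$ of $D'$ to the conormal lines $\C(x\ev_b,\ev_b)$ of $D$. The second components show that $A_6^t$ carries the surface $B'$, embedded by $6L'$, onto the surface $B$, embedded by $6L$. Use this to identify $B'$ with $B$. Then $A_6$ is a scalar $c_3$. The first components show that every $\ev_b$ is an eigenvector of $A_4^t$. These vectors form an irreducible cone that spans $V_4^\vee$, so $A_4$ is a scalar $c_2$.

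Now take a general $(f,g)\in D$, with node at $(b,x)$. Then $x\ne0$, $f(b)=-3x^2$ and $g(b)=2x^3$. The node of $(c_2f,c_3g)$ lies at a point $(b,x')$ over the same $b$. So $c_2=(x'/x)^2$ and $c_3=(x'/x)^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X=X_v$ be very general. After scaling the triple of $X'$, the given isomorphism $\phi$ is a point of one of the countably many families $W$ of Section \ref{extend}. It lies on one of the sections of Corollary \ref{section}. By Propositions \ref{linear} and \ref{scalar}, the triple of $X'$ is isomorphic to a scaling of the triple of $X$, and the same holds all along that section. So the two elliptic fibrations are isomorphic.

Compose $\phi$ with the map induced by this isomorphism. The result is a flat rational endomorphism of $H^3$ that preserves the line $\C\Omega$ at all nearby points of $V$. By Proposition \ref{local}(3) it is a scalar.
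\end{proof}

\begin{thebibliography}{OSS}
\bibitem[An]{An} A. Andreotti, \emph{On a theorem of Torelli}, Amer. J. Math. 80 (1958).
\bibitem[CDK]{CDK} E. Cattani, P. Deligne and A. Kaplan, \emph{On the locus of Hodge classes}, J. Amer. Math. Soc. 8 (1995).
\bibitem[Ch]{Ch} K. Chakiris, \emph{The Torelli problem for elliptic pencils}, in Topics in transcendental algebraic geometry, Ann. of Math. Studies 106, Princeton, 1984.
\bibitem[CD]{CD} C. Chen and H. Deng, \emph{On the generic degree of two-parameter period mappings}, arXiv:2408.12090.
\bibitem[Do]{Do} R. Donagi, \emph{Generic Torelli for projective hypersurfaces}, Compositio Math. 50 (1983).
\bibitem[DT]{DT} R. Donagi and L. Tu, \emph{Generic Torelli for weighted hypersurfaces}, Math. Ann. 276 (1987).
\bibitem[Fr]{Fr} R. Friedman, \emph{A new proof of the global Torelli theorem for K3 surfaces}, Ann. of Math. 120 (1984).
\bibitem[G1]{G1} P. Griffiths, \emph{On the periods of certain rational integrals I, II}, Ann. of Math. 90 (1969).
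\bibitem[G2]{G2} P. Griffiths, \emph{Periods of integrals on algebraic manifolds III}, Publ. Math. IHES 38 (1970).
\bibitem[HP]{HP} P. Hacking and Yu. Prokhorov, \emph{Smoothable del Pezzo surfaces with quotient singularities}, Compositio Math. 146 (2010).
\bibitem[JKS]{JKS} Y. Jiang, P. Kundu and H. M. Sun, \emph{On the Bogomolov--Gieseker inequality for tame Deligne--Mumford surfaces}, arXiv:2104.10614.
\bibitem[Ka]{Ka} Y. Kawamata, \emph{Abundance theorem for minimal threefolds}, Invent. Math. 108 (1992).
\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge, 1998.
\bibitem[MV]{MV} D. Morrison and C. Vafa, \emph{Compactifications of F-theory on Calabi--Yau threefolds II}, Nuclear Phys. B 476 (1996).
\bibitem[OSS]{OSS} C. Okonek, M. Schneider and H. Spindler, \emph{Vector bundles on complex projective spaces}, Birkh\"auser, 1980.
\bibitem[OR]{OR} J. C. Ottem and J. V. Rennemo, \emph{A counterexample to the birational Torelli problem for Calabi--Yau threefolds}, J. London Math. Soc. 97 (2018).
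\bibitem[R]{R} I. Reider, \emph{Vector bundles of rank 2 and linear systems on algebraic surfaces}, Ann. of Math. 127 (1988).
\bibitem[SX]{SX} M. Sheng and J. Xu, \emph{A global Torelli theorem for certain Calabi--Yau threefolds}, arXiv:1906.12037.
\bibitem[SB]{SB} N. I. Shepherd-Barron, \emph{Generic Torelli and local Schottky theorems for Jacobian elliptic surfaces}, arXiv preprint, 2020.
\bibitem[St]{St} J. Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. 31 (1976).
\bibitem[Sz]{Sz} B. Szendr\H{o}i, \emph{Calabi--Yau threefolds with a curve of singularities and counterexamples to the Torelli problem II}, Math. Proc. Cambridge Philos. Soc. 129 (2000).
\bibitem[U]{U} S. Usui, \emph{Generic Torelli theorem for quintic-mirror family}, Proc. Japan Acad. Ser. A 84 (2008).
\bibitem[V1]{V1} C. Voisin, \emph{A generic Torelli theorem for the quintic threefold}, in New trends in algebraic geometry, Cambridge, 1999.
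\bibitem[V2]{V2} C. Voisin, \emph{Schiffer variations and the generic Torelli theorem for hypersurfaces}, Compositio Math. 158 (2022).
\bibitem[W]{W} C.-L. Wang, \emph{On the incompleteness of the Weil--Petersson metric along degenerations of Calabi--Yau manifolds}, Math. Res. Lett. 4 (1997).
\end{thebibliography}
\end{document}
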